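\documentclass[10pt]{amsart}

\usepackage{amsmath, amsthm, amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\ini}{in}
\DeclareMathOperator{\dv}{div}

\title[K-stability of weighted complete intersections]{K-stability of Fano weighted complete intersections of small index}
\author{Claude}
\date{Autonomous unpublished manuscript}

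\begin{document}

\begin{abstract}
We prove that every smooth Fano weighted complete intersection of index one or two, other than the quadric surface, is K-stable. There is no restriction on the dimension or on the codimension. We also give a numerical criterion for K-stability which applies in higher index and to a large class of quasi-smooth varieties. The proof lifts a destabilizing valuation to the ambient polynomial ring and studies the initial forms of the partial derivatives $\partial/\partial x_i$.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

\subsection{} We work over $\C$. Let $P=\C[x_0,\dots,x_N]$ be graded by $\deg x_i=a_i\geq 1$, and let $\fm=(x_0,\dots,x_N)$. Let $f_1,\dots,f_k\in\fm^2$, with $k\geq1$, be a regular sequence of homogeneous polynomials of degrees $d_1,\dots,d_k$, and put
$$R:=P/(f_1,\dots,f_k),\qquad X:=\Proj R\subset\PP(a_0,\dots,a_N),\qquad n:=N-k.$$
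We assume throughout that $n\geq2$, that $X$ is well formed and quasi-smooth, and that its \emph{index}
$$I:=\sum_i a_i-\sum_j d_j$$
is positive. Thus $\Spec R$ is smooth outside the origin, and $X$ is a Fano variety with $-K_X=\cO_X(I)$.

Let $e$ be the largest order of the stabilizer in $\Gm$ of a point of $\Spec R\setminus\{0\}$. Then $X$ is smooth if and only if $e=1$ \cite{Dimca}. Every smooth well formed weighted complete intersection is quasi-smooth \cite[Corollary 2.14]{PS}. Finally, put
$$a:=\min_i a_i,\qquad \Lambda:=\frac{k+1}{a}-\sum_{j=1}^k\frac1{d_j}=\frac1a+\sum_{j=1}^k\Big(\frac1a-\frac1{d_j}\Big).$$
Since $d_j\geq 2a$, each term of the last sum is positive.

\begin{theorem}\label{main}
\begin{enumerate}
\item Assume that $X$ is smooth. If $I\leq2$ and $X$ is not the quadric surface, then $X$ is K-stable. The same conclusion holds, for any value of $I$, when
\begin{equation}\label{cond}
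I\,\Lambda<n+1.
\end{equation}
\item Assume that, for every $j$, we have $f_j\in\fm^3$ or $d_j>2e$. If \eqref{cond} holds, then $X$ is K-stable.
\end{enumerate}
\end{theorem}

By the Yau--Tian--Donaldson correspondence (see \cite{LXZ}), all these varieties carry K\"ahler--Einstein metrics. The links of the singularities $\Spec R$ therefore carry Sasaki--Einstein metrics (see \cite{CS}).

\subsection{} Here are some instances of the theorem.

\subsubsection{} Part (1) settles the K\"ahler--Einstein problem for all smooth Fano weighted complete intersections of index one or two. It applies, for example, to every smooth intersection of $k$ sextics in $\PP(1^{k+1},2^k,3^k)$ or in $\PP(1^{k+2},2^k,3^k)$.

\subsubsection{} Let $\varphi$ be Euler's function. When $X$ is smooth, Lemma \ref{euler} below gives $n+1-I\geq\sum_j\varphi(d_j)$. Hence \eqref{cond} holds, and $X$ is K-stable, as soon as $\varphi(d_j)\geq I$ for every $j$.

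\subsubsection{} One always has $k\leq n$ \cite[Lemma 5.7]{ELM}, so \eqref{cond} holds when $I\leq a$. In particular, by Part (2), a quasi-smooth Fano weighted complete intersection of index one is K-stable whenever its equations contain no quadratic monomial.

\subsubsection{} The proof goes as follows. If $X$ is not K-stable then, after adding a boundary, there is a valuation $v$ on $R$ whose graded ring is a K-semistable cone. We lift $v$ to a valuation $w$ on $P$ which takes the same value $t$ on all the $f_j$, with $t$ as small as possible. The initial forms $y_j$ of the $f_j$ define a K-semistable pair on $\Proj \gr_wP$, and the leading terms of the $\partial/\partial x_i$ are commuting locally nilpotent derivations of $\gr_wP$. By quasi-smoothness they span a space of rank at least $k$. If the rank is larger than $k$, they destabilize the pair. If it equals $k$, they span the rational vector fields $\partial/\partial y_j$. The minimality of $t$ forces one of these to have a pole, and the pole destabilizes the pair. A borderline case, caused by quadratic equations, needs an additional argument.

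For a one-parameter subgroup acting linearly on $\PP^N$, the comparison between the weights of the equations and the rank of their Jacobian matrix is the basis of Benoist's estimates \cite[\S3]{Benoist}. The use of derivations of negative degree to split a graded ring goes back to Wahl \cite{Wahl}.

\subsection{} Smooth Fano complete intersections in $\PP^N$, other than quadrics, are conjectured to be K-stable \cite[Conjectures 1.1 and 1.2]{CDG}; see also \cite{XZ}. For hypersurfaces in $\PP^N$, the cases $I=1$ and $I=2$ are due to Fujita \cite{FujitaAlpha} and to Abban and Zhuang \cite{AZ1}. Sano and Tasin \cite{ST} extended both to smooth weighted hypersurfaces, and further weighted hypersurfaces are treated in \cite{CFST}. These are the results closest to Part (1), which extends them to arbitrary codimension.

In higher codimension, the results we know of that cover \emph{every} member of a family concern:
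\begin{enumerate}
\item smooth complete intersections of index one in $\PP^N$ with $n\geq10k$ \cite{Zhuang20}, or of multidegree $(2,n)$ \cite{Hu};
\item smooth threefolds, see \cite{Zhuang20, AZ2};
\item quasi-smooth terminal threefolds of index one, a case recently completed by Okada \cite{Okada} and Morita \cite{Morita}.
\end{enumerate}
General complete intersections are treated in \cite{CDG}.

Theorem \ref{main} does not prove the conjectures of \cite{CDG} in large index. Part (2) does not cover quadratic monomials in the presence of points with large stabilizer, so it does not contain the results of \cite{Okada, Morita}. The numerical ranges are compared in Section \ref{appendix}.

\section{The valuative criterion on the affine cone}

\subsection{Cones and homogeneous valuations.}\label{cones}
By a \emph{cone} we mean a finitely generated normal graded domain $B=\bigoplus_{u\geq0}B_u$, with $B_0=\C$, such that $\Gm$ acts freely in codimension one on $\Spec B$, and such that the canonical module of $B$ is generated by one homogeneous form $\Omega$. If $\iota=\deg\Omega$, then $-K_{\Proj B}=\cO(\iota)$. The rings $P$ and $R$ are cones.

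Valuations are trivial on $\C$, real valued and Abhyankar. We do not require them to be non-negative on $B$. A valuation $\nu$ of $\Frac B$ is \emph{homogeneous} if it is $\Gm$-invariant. We then put
$$A(\nu):=\nu\Big(\Omega\Big/\frac{d\phi_1}{\phi_1}\wedge\dots\wedge\frac{d\phi_D}{\phi_D}\Big),\qquad
S(\nu):=\lim_{u\to\infty}\frac1{u\dim B_u}\,\max\sum_{g\in\mathcal B}\nu(g).$$
Here $D=\dim B$, the maximum is over the bases $\mathcal B$ of $B_u$, and $\phi_1,\dots,\phi_D$ is any transcendence basis on which $\nu$ is monomial. The number $A(\nu)$ does not depend on the $\phi_i$ and is unchanged by finite field extensions (see for instance \cite{Temkin}). It is the log discrepancy when $\nu\geq0$ on $B$.

For a boundary $\Delta=\sum_l\lambda_l\dv(g_l)$, where the $g_l\in B$ are homogeneous and $\lambda_l\in\Q_{\geq0}$, we put
$$\beta_\Delta(\nu):=A(\nu)-\sum_l\lambda_l\,\nu(g_l)-\Big(\iota-\sum_l\lambda_l\deg g_l\Big)S(\nu).$$
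This is unchanged when a multiple of the degree is added to $\nu$ on homogeneous elements. A divisor $E$ over $\Proj B$ defines the homogeneous valuation $g\mapsto\ord_E(\dv g)$, for which $\beta_\Delta$ is the usual $\beta$-invariant. Up to adding a multiple of the degree, every homogeneous valuation comes in this way from a valuation on $\Proj B$.

We use the following results on a log Fano pair $(Y,\Delta)$ with $Y=\Proj B$. We write $\delta$ for its stability threshold.

\begin{itemize}
\item[(K1)] The pair is K-semistable if and only if $\delta\geq1$, that is, $\beta_\Delta\geq0$ \cite{FujitaVal, Li, BJ}. If a torus acts on the pair, it suffices to test invariant valuations \cite{Zhuang21}. The pair is K-stable if and only if $\delta>1$ \cite[Theorem 1.6]{LXZ}.
\item[(K2)] If $\delta\leq1$, then $\delta$ is rational and is computed by a divisor $E$. If $\delta<1$, there is an effective $\Q$-divisor $H\sim_\Q-(K_Y+\Delta)$ such that $(Y,\Delta+(1-\delta)H)$ is a K-semistable log Fano pair \cite[Theorems 1.2 and 1.8]{LXZ}. It follows that $\ord_E H=0$ and that $\beta(E)=0$ for the new pair.
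\item[(K3)] If the pair is K-semistable and $\beta_\Delta(E)=0$, then $E$ induces a special test configuration with vanishing Futaki invariant \cite[Theorem 4.1]{BX}. Its central fibre is K-semistable \cite[Lemma 3.1]{LWX}.
\item[(K4)] K-semistability is open in $\Q$-Gorenstein families of log Fano pairs \cite{BLX}.
\end{itemize}

In (K3), let $v$ be a multiple of $\ord_E$ which is integer valued on $B$. The Rees algebra of $v$ is the section ring of a $\Q$-Cartier Weil divisor on the test configuration. The latter is klt, and is smooth at the codimension one points of its central fibre $Y_0$. By \cite[Corollary 5.25]{KM} and Kawamata--Viehweg vanishing, $\gr_vB$ is therefore the section ring of a Weil divisor $L_0$ on $Y_0$, and $-K_{Y_0}\sim\iota L_0$. So $\gr_vB$ is a Gorenstein cone. The boundary of the central fibre is $\sum_l\lambda_l\dv(\ini_vg_l)$.

\subsection{Two estimates on valuations.}
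Let $B^{\leq0}\subset B^{\leq1}\subset\cdots$ be an exhaustive filtration of $B$ by graded subspaces. We write $\ell(g)$ for the smallest $j$ such that $g\in B^{\leq j}$, and we put
$$\bar\ell:=\limsup_{u\to\infty}\frac1{u\dim B_u}\sum_{j\geq1}\dim\big(B_u/B_u^{\leq j-1}\big).$$
Any two filtrations of $B_u$ have a common adapted basis. Consequently, for homogeneous valuations $\mu,\nu$ and $p\geq0$,
\begin{equation}\label{twofil}
\nu\geq\mu-p\,\ell\ \text{ on homogeneous elements}\quad\Longrightarrow\quad S(\nu)\geq S(\mu)-p\,\bar\ell.
\end{equation}

The first part of the next lemma is a standard estimate (compare \cite{FO}).

\begin{lemma}\label{count}
Let $B$ be a cone of dimension $D$.
\begin{enumerate}
\item If $\mu\geq0$ is a homogeneous valuation on $B$ and $h\neq0$ is homogeneous of positive degree, then $D\,S(\mu)\geq\mu(h)/\deg h$.
\item Suppose that there are constants $\alpha>0$ and $C$ such that each quotient $B_u/B_u^{\leq j-1}$ embeds into some $B_{u'}$ with $u'\leq u-j\alpha+C$. Then $D\,\bar\ell\leq1/\alpha$. The inequality is strict if $\ell(g)\leq\tau\deg g$ for some $\tau<1/\alpha$ and all homogeneous $g$.
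\end{enumerate}
\end{lemma}

\begin{proof}
We have $\dim B_u\sim c\,u^{D-1}$ for some $c>0$, and $\int_0^{1/\alpha}(1-\alpha x)^{D-1}dx=1/(\alpha D)$. For (1), take $\alpha=\deg h$ and note that $\mu\geq j\mu(h)$ on $h^jB_{u-j\alpha}$. For (2), sum the bounds over $j$. Under the additional hypothesis, the integral stops at $x=\tau$.
\end{proof}

\begin{lemma}\label{disc}
Suppose that $\Frac B=F(y)$ with $y$ transcendental over the field $F$, and that $\Omega=dy\wedge\Omega_F$ for a top degree form $\Omega_F$ on $F$. Let $\partial=\partial/\partial y$, and let $\mu$ be a valuation such that $\inf_{g}\mu(\partial g/g)=-p<0$. Then the formula
$$\nu(g):=\min_{j\geq0}\mu(\partial^jg)\qquad(g\in F[y])$$
defines a valuation, and $A(\nu)=A(\mu)-p$.
\end{lemma}

\begin{proof}
Extend $\mu$ to $\overline F(y)$. Since $\mu$ is Abhyankar, this extension is a Gauss valuation: there are $c\in\overline F$ and $\varrho\in\mathbb R$ such that
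$$\mu\Big(\sum_i g_i(y-c)^i\Big)=\min_i\big(\mu(g_i)+i\varrho\big).$$
Then $\mu(\partial g/g)\geq-\varrho$. Equality holds whenever $g_0=0$, in particular for the minimal polynomial of $c$ over $F$. So $\varrho=p$, and $\nu(g)=\min_i\mu(g_i)$.

Thus $\mu$ and $\nu$ agree on $F(c)$. Both are monomial in $y-c$, with weights $p$ and $0$ respectively. As $\Omega=d(y-c)\wedge\Omega_F$, we obtain $A(\mu)=A(\nu)+p$.
\end{proof}

\subsection{Weights and degrees in the smooth case.}

\begin{lemma}\label{euler}
If $X$ is smooth, then
$$n+1-I\geq\sum_j\varphi(d_j)\geq2\sum_j\Big(1-\frac1{d_j}\Big).$$
The two extreme terms are equal only if $X$ is an intersection of quadrics in $\PP^N$. In particular, if $I\leq2$ then $I\Lambda\leq n+1$, and equality also forces $X$ to be such an intersection.
\end{lemma}

\begin{proof}
For $q\geq2$, consider the subspace of $\C^{N+1}$ spanned by the coordinates with $q\mid a_i$. Since $e=1$, it meets $\Spec R$ only at the origin. So the number of equations which are nonzero on it is at least its dimension. The degree of such an equation is a multiple of $q$, and is larger than $q$ because $f_j\in\fm^2$. Multiplying by $\varphi(q)$ and summing over $q$ gives
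$$\sum_i(a_i-1)\leq\sum_j\ \sum_{q\mid d_j,\ 1<q<d_j}\varphi(q)=\sum_j\big(d_j-1-\varphi(d_j)\big).$$
Since $n+1-I=\sum_j(d_j-1)-\sum_i(a_i-1)$, this is the first inequality. We have $\varphi(d)\geq2(1-1/d)$, with equality only for $d=2$. If all the $d_j$ equal $2$, the display shows that all the $a_i$ equal $1$. The last assertion follows from $\Lambda\leq1+\sum_j(1-1/d_j)$.
\end{proof}

\section{Lifting a valuation to the ambient space}\label{seclift}

In this section we fix rational numbers $\eta,\sigma\geq0$, nonzero homogeneous elements $G,h\in R$ of positive degrees, and a nonzero integer valued multiple $v$ of a divisorial valuation over $X$. We put
$$q:=\deg G,\qquad\Delta:=\eta\dv(G)+\frac\sigma{\deg h}\dv(h),\qquad\theta:=\frac{I-\eta q-\sigma}{n+1},\qquad M:=N+1.$$
We make the following assumptions:
\begin{equation}\label{setting}
\left\{\begin{array}{l}
(X,\Delta)\text{ is a K-semistable log Fano pair,}\\[2pt]
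\beta_\Delta(v)=0\quad\text{and}\quad v(h)=0,\\[2pt]
\theta\Lambda+\eta q/a\leq1.
\end{array}\right.
\end{equation}
The last one implies $\theta+\eta q<a$. By Subsection \ref{cones}, $W:=\gr_vR$ is a Gorenstein cone, and $\Proj W$ with the induced boundary is K-semistable. The ring $W$ has two gradings, which we call the \emph{degree} and the \emph{weight}. We write $T(v)$ for the supremum of $v(g)/\deg g$ over the nonzero homogeneous $g\in R$ of positive degree.

\subsection{Lifts.}

\begin{definition}
Let $t\in\Q_{>0}$. A \emph{lift of $v$ of level $t$} is a homogeneous valuation $w\geq0$ on $P$, with values in $\Q$, such that:
\begin{itemize}
\item $w(f_j)=t$ for all $j$, and $w(g)\leq v(g|_X)$ for all $g\in P$;
\item the induced map from $B:=\gr_wP$ to $W$ is surjective, and its kernel is generated by the elements $y_j:=\ini_wf_j$.
\end{itemize}
The lift is \emph{split} if $B=W'[y_1,\dots,y_k]$ for a bigraded subring $W'$ which maps isomorphically onto $W$.
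\end{definition}

For the degree, $B$ has the same Hilbert series as $P$, hence as $W[y_1,\dots,y_k]$. So the $y_j$ form a regular sequence, and $B$ is normal and Gorenstein. Since the filtrations are finite in each degree, every homogeneous $g\in R$ has a homogeneous preimage $\tilde g\in P$ with $w(\tilde g)=v(g)$.

\begin{lemma}\label{lifts}
Lifts exist. If their levels are bounded away from $0$, there is a lift of smallest level, and it is not split.
\end{lemma}

\begin{proof}
Fix a bihomogeneous presentation $W=\C[Z_1,\dots,Z_s]/(r_\alpha)$, and let $L$ bound the degrees of the $r_\alpha$. Suppose we are given the following data.
\begin{itemize}
\item Homogeneous elements $z_i\in P$ whose images in $R$ have the $Z_i$ as initial forms. The map $\C[Z,Y]\to P$ given by $Z_i\mapsto z_i$, $Y_j\mapsto f_j$ is then surjective.
\item Elements $\tilde r_\alpha$ of its kernel, homogeneous for the degree, such that $\tilde r_\alpha(Z,0)-r_\alpha$ only involves monomials of weight larger than that of $r_\alpha$.
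\end{itemize}
Call $t\in\Q_{>0}$ \emph{admissible} if, when the $Y_j$ are given weight $t$, no monomial of $\tilde r_\alpha$ has smaller weight than $r_\alpha$, for any $\alpha$.

Let $t$ be admissible, and let $w$ be the induced filtration on $P$. Then $\gr_wP$ is a quotient of $B':=\C[Z,Y]/(\ini\tilde r_\alpha)$, and $B'/(Y)=W$. So the Hilbert series of $B'$ is coefficientwise at most that of $W[Y]$, which is that of $P$. Hence $B'=\gr_wP$, and the $Y_j$ form a regular sequence in this ring. It is therefore a domain, and $w$ is a lift of level $t$.

Such data exist, because the relations of $\gr_vR$ lift to relations of $R$. Every large $t$ is admissible, so lifts exist.

Conversely, let $w$ be a lift of level $t$. Choose the $z_i$ so that $\ini_wz_i$ maps to $Z_i$. Each $r_\alpha$ extends to a bihomogeneous relation of $B$, which lifts to a relation $\tilde r_\alpha$ of $P$. This gives data for which $t$ is admissible. If $w$ is split, we may take $\ini_wz_i\in W'$ and $\ini\tilde r_\alpha=r_\alpha$. Then the monomials of $\tilde r_\alpha$ involving $Y$ have strictly larger weight than $r_\alpha$, so some $t'<t$ is admissible.

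Finally, for fixed data, admissibility amounts to finitely many inequalities $jt\geq c$ with $1\leq j\leq L$ and $c\in\Z$. So either every $t>0$ is admissible, or there is a smallest admissible value and it lies in $\frac1{L!}\Z$. The lemma follows.
\end{proof}

Let $w$ be a lift of level $t$. We denote again by $G$ and $h$ the elements $\ini_w\tilde G$ and $\ini_w\tilde h$ of $B$, and we put $c_j:=1-\theta/d_j\in(0,1)$.

\begin{lemma}\label{semistable}
The ring $B$ is a cone. Every homogeneous valuation $\nu$ of $\Frac B$ satisfies
\begin{equation}\label{beta}
\beta_B(\nu):=A(\nu)-\sum_jc_j\,\nu(y_j)-\eta\,\nu(G)-\frac\sigma{\deg h}\,\nu(h)-\theta M\,S(\nu)\geq0.
\end{equation}
\end{lemma}

\begin{proof}
The $(y_1,\dots,y_k)$-adic filtration degenerates $B$ to $W[y_1,\dots,y_k]$. The latter is a cone, hence so is $B$: freeness in codimension one is an open condition in the projective family. Since
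$$\sum_ia_i-\sum_jc_jd_j-\eta q-\sigma=\theta(n+1)+\theta k=\theta M,$$
the function $\beta_B$ is the $\beta$-invariant of the boundary $\sum_jc_j\dv(y_j)+\eta\dv(G)+\frac\sigma{\deg h}\dv(h)$. By (K4), it suffices to prove that the corresponding pair on $\Proj W[y]$ is K-semistable.

This pair is log Fano, since its cone is a product of klt pairs. By (K1), we need only test homogeneous valuations $\nu$ which are invariant under the torus scaling the $y_j$. Such a valuation is the Gauss extension of a valuation $\nu_W$ on $W$, with weights $\tau_j=\nu(y_j)$. We have
$$A(\nu)=A(\nu_W)+\sum_j\tau_j,\qquad M\,S(\nu)=(n+1)S(\nu_W)+\sum_j\tau_j/d_j.$$
As $1-c_j-\theta/d_j=0$, the $\beta$-invariants of $\nu$ and $\nu_W$ are equal, and the second is non-negative.
\end{proof}

\subsection{The initial forms of the partial derivatives.}
The following proposition is the main step of the proof.

\begin{proposition}\label{key}
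Assume \eqref{setting}. There is a lift of $v$ of smallest level $t$, and at least one of the following holds.
\begin{itemize}
\item[(A)] $\theta\Lambda+\eta q/a=1$.
\item[(B)] There are an index $j$, an integer $p\geq1$ and a rational number $m\geq1/e$ such that $d_j-p/m\geq a$ and
\begin{equation}\label{ineqB}
1-p+\frac{(\theta+\eta q)\,p}{d_j-p/m}-(\theta+\sigma)\,m\geq0.
\end{equation}
Moreover $d_jm>2$ if $f_j\in\fm^3$.
\end{itemize}
If $a=1$ and $T(v)<t$, then {\rm(B)} holds, and it does so with strict inequality in \eqref{ineqB} in case $p=m=1$ and $d_j=2$.
\end{proposition}

We first consider an arbitrary lift $w$, of level $t$. The part of weight zero of $B$ is
$$\bar R:=P/\{w>0\}=R/\{v>0\}.$$
It is the homogeneous coordinate ring of the centre of $v$, and it contains $h$. Let $\fn$ be its irrelevant ideal, and let $h_{ij}\in\fn$ be the class of $\partial f_j/\partial x_i$. By quasi-smoothness, the $k\times k$ minors of the matrix $(h_{ij})$ generate an $\fn$-primary ideal. In particular this matrix has rank $k$.

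Let $b$ be the maximum of $w(g)-w(\partial g/\partial x_i)$ over all $i$ and all nonzero $g\in P$. It is attained on any finite set whose initial forms generate $B$. Since some $h_{ij}$ is nonzero, $b\geq t$.

Each $\partial/\partial x_i$ induces a derivation $\xi_i$ of $B$, of degree $-a_i$ and weight $-b$. The $\xi_i$ are not all zero. They commute, they are locally nilpotent, and they kill $\bar R$. They also preserve $\Omega$, since their divergences have negative degree. Finally,
$$\xi_iy_j=h_{ij}\ \text{ if }b=t,\qquad\qquad\xi_iy_j=0\ \text{ if }b>t.$$

\begin{lemma}\label{fields}
Let $\xi_{i_1},\dots,\xi_{i_r}$ be linearly independent over $\Frac B$. Let $\ell(g)$ be the largest order of a monomial in these derivations which does not kill $g$. Then $\nu:=-\ell$ is a homogeneous valuation, and
$$A(\nu)=-r,\qquad M\,S(\nu)\geq-r/a,\qquad\nu(G)\geq-q/a,\qquad\nu(h)=0.$$
The second inequality is strict if $a=1$ and $\ell\leq\tau\deg$ for some $\tau<1$.
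\end{lemma}

\begin{proof}
Let $F\subset\Frac B$ be the common kernel of the chosen derivations. There are $u_1,\dots,u_r\in\Frac B$ such that $B\subset F[u_1,\dots,u_r]$ and $\xi_{i_l}=\partial/\partial u_l$. Then $\ell$ is the degree in the $u_l$. As $\Omega$ is invariant, it has the form $du_1\wedge\dots\wedge du_r\wedge\Omega_F$. This gives $A(\nu)=-r$. The assertions on $G$ and $h$ are clear.

If $g\in P$ has total exponent at most $j$ in $x_{i_1},\dots,x_{i_r}$, then $\ell(\ini_wg)\leq j$. So $\dim(B_u/B_u^{\leq j})$ is at most the number of monomials of degree $u$ whose total exponent in these variables exceeds $j$. The average exponent of $x_i$ in the monomials of degree $u$ is asymptotic to $u/(Ma_i)$. Summing over $j$, we obtain
$$M\,\bar\ell\leq\sum_l1/a_{i_l}\leq r/a.$$

Suppose that $a=1$ and $\ell\leq\tau\deg$ with $\tau<1$. If some $a_{i_l}$ exceeds $1$, the second inequality above is strict. Otherwise the first one is: the terms with $j>\tau u$ vanish for $B$, whereas they make up a positive proportion of the sum for $P$.
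\end{proof}

\begin{lemma}\label{level}
For every lift we have $b=t$ and $t\geq T(v)>0$.
\end{lemma}

\begin{proof}
Suppose that $b>t$, and apply Lemma \ref{fields} to a single nonzero $\xi_i$. Then $\nu(y_j)=0$ for all $j$, and
$$\beta_B(\nu)\leq-1+(\theta+\eta q)/a<0,$$
contradicting \eqref{beta}. So $b=t$.

Let $g\in R_u$ be nonzero. Some partial derivative of $\tilde g$, of order at most $u$, is a nonzero constant. Hence $v(g)=w(\tilde g)\leq ub=ut$. Finally $T(v)>0$, since $v$ is not trivial.
\end{proof}

\begin{proof}[Proof of Proposition \ref{key}]
By Lemmas \ref{lifts} and \ref{level}, there is a lift $w$ of smallest level $t$, and it is not split. Let $\mathcal F$ be the $\Frac B$-vector space spanned by the $\xi_i$. Since $\xi_iy_j=h_{ij}$, its dimension is at least $k$.

We make one remark for later use. The ring $B$ is generated by the $y_j$ and by elements lifting generators of $W$. So if $T(v)<t$, there is $\tau<1$ such that every nonzero bihomogeneous element of degree $u$ has weight at most $\tau tu$. All weights are non-negative. Therefore:
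\begin{equation}\label{tau}
\begin{array}{c}
\text{if $T(v)<t$, then $B_u$ is killed by any product}\\
\text{of more than $\tau u$ derivations of weight $-t$.}
\end{array}
\end{equation}
This remains true for derivations of a localization of $B$ at an element of $\bar R$.

\smallskip
\emph{Step 1: the case $\dim\mathcal F\geq k+1$.} Apply Lemma \ref{fields} to $k+1$ independent derivations. Since $\xi_iy_j\in\bar R$, we have $\nu(y_j)\geq-1$. Hence
$$0\leq\beta_B(\nu)\leq-(k+1)+\sum_jc_j+\frac{\eta q}a+\frac{\theta(k+1)}a=-1+\theta\Lambda+\frac{\eta q}a\leq0.$$
So (A) holds. If $a=1$ and $T(v)<t$, then the middle inequality is strict by \eqref{tau}, and this case cannot occur.

\smallskip
\emph{Step 2: a vector field with a pole.} From now on, $\dim\mathcal F=k$. Let $\partial_1,\dots,\partial_k$ be the basis of $\mathcal F$ defined by $\partial_jy_l=\delta_{jl}$. Let $h_J$ be a nonzero maximal minor of $(h_{ij})$, formed with a set $J$ of $k$ indices $i$. Cramer's rule gives
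\begin{equation}\label{cramer}
\partial_j=\sum_{i\in J}\gamma_{ij}\,\xi_i,\qquad\gamma_{ij}\in h_J^{-1}\bar R,\qquad\deg\gamma_{ij}=a_i-d_j.
\end{equation}
The $\xi_i$ kill the coefficients $\gamma_{ij}$. So the $\partial_j$ commute, preserve $\Omega$, kill $\bar R$, and are locally nilpotent on $B[1/h_J]$. The derivation $\partial_j$ has degree $-d_j$ and weight $-t$.

If all the $\partial_j$ preserved $B$, then $B$ would be the polynomial ring in the $y_j$ over their common kernel, and $w$ would be split. So some $\partial:=\partial_j$ does not preserve $B$. We write $d:=d_j$. As $B$ is normal, there are prime divisors $\Gamma\subset\Spec B$ whose local ring is not preserved by $\partial$. We call them the \emph{poles}. By \eqref{cramer}, every pole is a component of the zero locus of $\fn B$. So the poles are finite in number and $\Gm$-invariant.

For a pole $\Gamma$, put
$$p_\Gamma:=-\inf_g\ord_\Gamma(\partial g/g),\qquad m_\Gamma:=\inf\Big\{\frac{\ord_\Gamma g}{\deg g}\ :\ g\in\fn\setminus\{0\}\text{ homogeneous}\Big\}.$$
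Then $p_\Gamma$ is a positive integer and $m_\Gamma>0$. We choose a pole $\Gamma$ for which $p_\Gamma/m_\Gamma$ is maximal, and we write $\mu=\ord_\Gamma$, $p=p_\Gamma$ and $m=m_\Gamma$.

\smallskip
\emph{Step 3: bounds on $p$ and $m$.} The ring $\bar R$ is finite over the subring generated by the maximal minors. So we can choose $J$ such that $h_J\neq0$ and $\mu(h_J)=m\deg h_J$. Then $\mu(\gamma_{ij})\geq m(a_i-d)$.

The derivation $\xi_i$ preserves the local ring of $\Gamma$ and kills the element $h_J$ of its maximal ideal. It therefore preserves this maximal ideal, and $\mu(\xi_ig)\geq\mu(g)$ for all $g$. By \eqref{cramer}, we get $p\leq(d-a)m$, that is,
$$d-p/m\geq a.$$

The homogeneous $g\in\bar R$ with $\mu(g)>m\deg g$ span a prime ideal, different from $\fn$. It defines an irreducible subcone of $\Spec R$. At a general point of this subcone, the nonzero coordinates are the $x_i$ whose classes satisfy $\mu(x_i)=ma_i$. The greatest common divisor $e'$ of their degrees is the order of the stabilizer of that point, and $me'$ is a positive integer. Hence $m\geq1/e$.

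In the expansion of the determinant $h_J$, some term has valuation $m\deg h_J$. Each of its factors then has valuation equal to $m$ times its degree. So $\mu(h_{ij})=m(d-a_i)$ for some $i$. If $f_j\in\fm^3$, then $h_{ij}\in\fn^2$, so that $\mu(h_{ij})\geq2$ and $dm>2$.

\smallskip
\emph{Step 4: the order of nilpotence.} Put $\alpha:=d-p/m$, and let $\ell(g)$ be the largest $l$ such that $\partial^lg\neq0$. For $l\geq1$, let $s_l:=\lceil lp/(m\deg h_J)\rceil$. For $g\in B$ and any pole $\Gamma'$, our choice of $\Gamma$ gives
$$\ord_{\Gamma'}\big(h_J^{s_l}\,\partial^lg\big)\geq\frac{lp}m\,m_{\Gamma'}-l\,p_{\Gamma'}\geq0.$$
So $h_J^{s_l}\partial^l$ maps $B_u$ into some $B_{u'}$ with $u'\leq u-l\alpha+\deg h_J$, and its kernel is $B_u^{\leq l-1}$. Lemma \ref{count}(2) gives
\begin{equation}\label{ellbar}
M\,\bar\ell\leq1/\alpha.
\end{equation}
Applying the same maps to large powers of $G$, we also get $\ell(G)\leq q/\alpha$. If $\alpha=1$ and $T(v)<t$, then \eqref{ellbar} is strict, by \eqref{tau}.

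\smallskip
\emph{Step 5: the test valuation.} Let $F$ be the kernel of $\partial$ in $\Frac B$. Then $B\subset F[y_j]$ and $\partial=\partial/\partial y_j$. Since $\partial$ preserves $\Omega$, Lemma \ref{disc} applies. The valuation
$$\nu(g):=\min_{l\geq0}\mu(\partial^lg)$$
is homogeneous, and $A(\nu)=1-p$. We have $\nu\geq\mu-p\,\ell$, and therefore
$$\nu(G)\geq-pq/\alpha,\qquad M\,S(\nu)\geq m-p/\alpha.$$
The second bound follows from \eqref{twofil}, \eqref{ellbar} and Lemma \ref{count}(1) applied to $h_J$. Moreover $\nu(y_l)\geq0$ for all $l$, and $\nu(h)=\mu(h)\geq m\deg h$. Inserting these bounds into \eqref{beta} gives \eqref{ineqB}. When $p=m=1$ and $d=2$ we have $\alpha=1$, so the last assertion of the proposition follows from Step 4.
\end{proof}

\subsection{} We shall also need the invariants of a lift.

\begin{lemma}\label{ambient}
A lift $w$ of level $t$ satisfies
$$A(w)=A(v)+kt,\qquad M\,S(w)=(n+1)S(v)+t\sum_j\frac1{d_j},\qquad A(w)\geq M\,S(w).$$
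\end{lemma}

\begin{proof}
After rescaling, we may assume that $w$ is integer valued. Let $\mathcal P$ and $\mathcal R$ be the extended Rees algebras of $w$ and $v$ over $\C[s]$. They are normal and Gorenstein. The order of vanishing along $s=0$ is the Gauss extension of $w$, respectively $v$, with weight $1$ on $s$. So their canonical modules are generated by $s^{-A(w)}\Omega_P\wedge ds$ and $s^{-A(v)}\Omega_R\wedge ds$, where $\Omega_R$ is the residue of $\Omega_P/(f_1\cdots f_k)$. The ring $\mathcal R$ is the quotient of $\mathcal P$ by the regular sequence $(s^{-t}f_j)_j$. Adjunction gives the first formula.

The second holds because $B$ and $W[y]$ have the same bigraded Hilbert series.

Since $w(\tilde h)=0$, the valuation $w$ comes from a valuation on $\PP(a_0,\dots,a_N)$. The stability threshold of $\cO(1)$ on this toric variety is $Ma\geq M$ \cite[\S7]{BJ}, which gives the inequality.
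\end{proof}

\section{Proof of Theorem \ref{main} and a variant}

\subsection{} Suppose that $X$ is not K-stable. By (K2), the first two assumptions of \eqref{setting} hold for suitable $v$, $h$ and $\sigma$, with $\eta=0$. Here $\sigma=(1-\delta(X))I$. If $\sigma=0$, we take for $h$ any homogeneous element of positive degree with $v(h)=0$. Under the hypotheses of either part of the theorem, we have $I\Lambda\leq n+1$, by \eqref{cond} or by Lemma \ref{euler}. So the third assumption holds as well, and Proposition \ref{key} applies.

\subsubsection{}\label{parttwo} We begin with Part (2). We have $\theta\Lambda<1$, so (B) holds. By hypothesis, $d_jm>2$.

If $p=1$, the left-hand side of \eqref{ineqB} is at most
$$\theta m\Big(\frac1{d_jm-1}-1\Big)<0.$$
If $p\geq2$, we use $\theta<a$ and $m>1/d_j$. The left-hand side is at most
$$1-p\Big(1-\frac\theta a\Big)-\theta m<-1+\theta\Big(\frac2a-\frac1{d_j}\Big)\leq-1+\theta\Lambda<0.$$
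Both cases are impossible, and Part (2) is proved.

\subsubsection{}\label{smoothss} From now on, $X$ satisfies the hypotheses of Part (1). Then $e=1$, so $m\geq1$ in (B). Put $\varepsilon:=(\theta+\eta q)/a<1$. Whenever \eqref{setting} holds, the left-hand side of \eqref{ineqB} is at most
\begin{equation}\label{smoothB}
1-p+p\,\varepsilon-(\theta+\sigma)m\ \leq\ \varepsilon-(\theta+\sigma)\ \leq\ \eta q-\sigma.
\end{equation}
So (B) is impossible when $\sigma>\eta q$.

If $\delta(X)<1$, then $\sigma>0=\eta$ and $\theta\Lambda<1$, so that neither (A) nor (B) holds. Hence $X$ is K-semistable, $\sigma=0$, and
$$A(v)=I\,S(v).$$

\subsubsection{} We claim that
\begin{equation}\label{T2S}
T(v)\leq2S(v).
\end{equation}
Otherwise there is $G\in R_q$ with $v(G)>2qS(v)$. For a small rational $\eta>0$, the pair $(X,\eta\dv G)$ is log Fano, and its stability threshold $\delta'$ satisfies
$$\delta'\leq\frac{I\,S(v)-\eta\,v(G)}{(I-\eta q)\,S(v)}<1.$$
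By (K2), the first two assumptions of \eqref{setting} hold for this $G$ and $\eta$, for new choices of the valuation and of $h$, and for
$$\sigma=(1-\delta')(I-\eta q)\geq\eta\Big(\frac{v(G)}{S(v)}-q\Big)>\eta q.$$

We check that $\theta\Lambda+\eta q/a<1$. If \eqref{cond} holds, this is true as soon as $\eta$ is small, because $\theta\leq I/(n+1)$. If $I\leq2$, it follows from
$$\theta\Lambda\leq1-\frac{\eta q+\sigma}I<1-\eta q.$$
So Proposition \ref{key} applies and (A) fails. By \eqref{smoothB}, (B) fails too. This proves \eqref{T2S}.

\subsubsection{} We now apply Proposition \ref{key} to $v$ itself, with $\eta=\sigma=0$. Let $w$ be a lift of smallest level $t$.

If (A) holds, then $I\Lambda=n+1$, and $a=1$ by Lemma \ref{euler}. If (B) holds, then all the inequalities leading to \eqref{smoothB} are equalities. This forces $p=m=a=1$ and $d_j=2$, with equality in \eqref{ineqB}. So $a=1$ in both cases, and the last assertion of Proposition \ref{key} excludes $T(v)<t$. Hence
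$$t\leq T(v)\leq2S(v).$$
Combining this with Lemmas \ref{ambient} and \ref{euler}, we obtain
$$(n+1-I)\,S(v)\leq t\sum_j\Big(1-\frac1{d_j}\Big)\leq2S(v)\sum_j\Big(1-\frac1{d_j}\Big)\leq(n+1-I)\,S(v).$$
Since $S(v)>0$, equality holds throughout. Therefore $X$ is an intersection of quadrics in $\PP^N$, and
$$A(w)=M\,S(w),\qquad t=2S(v)=2S(w).$$

\subsubsection{} It remains to exclude this situation. We have $k\geq2$: a quadric hypersurface has $I=n$ and $I\Lambda=3n/2\geq n+1$, so it satisfies neither hypothesis of Part (1).

The valuation $w$ is a nonzero multiple of a divisorial valuation over $\PP^N$, and its $\beta$-invariant vanishes. As $\PP^N$ is K-polystable, (K3) shows that $w$ is monomial in suitable linear coordinates. Its weights $w_0,\dots,w_N$ are not all equal, and their average is $S(w)$. Let $\lambda$ be a nontrivial one-parameter subgroup of $\mathrm{SL}_{N+1}$ whose weights are a positive multiple of $(w_i-S(w))_i$. Since $w(f_j)=2S(w)$ for all $j$, every linear combination of the $f_j$ has a limit under $\lambda$.

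By Bertini's theorem and the smoothness of $X$, two general linear combinations $Q_1,Q_2$ define a smooth intersection of codimension two. So the binary form $\det(s_1Q_1+s_2Q_2)$ has $N+1$ distinct roots \cite[Chapter 2]{Reid}. The limits $Q_1',Q_2'$ are fixed by $\lambda$ and give the same binary form. They can therefore be diagonalized simultaneously, with pairwise distinct ratios of coefficients. A linear map preserving both is then diagonal with entries $\pm1$. This contradicts the nontriviality of $\lambda$, and completes the proof of Theorem \ref{main}. \qed

\subsection{A variant in arbitrary index.}
When $\delta(X)<1$, the arguments of \ref{parttwo} and \ref{smoothss} use the numerical hypothesis only through the inequality $\theta\Lambda<1$, where $\theta=\delta(X)I/(n+1)$. They therefore prove the following bound.

\begin{theorem}
Assume that $X$ is smooth, or that for every $j$ we have $f_j\in\fm^3$ or $d_j>2e$. Then
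$$\delta(X)\geq\min\Big(1,\frac{n+1}{I\Lambda}\Big).$$
\end{theorem}

\section{Appendix: comparison with earlier criteria in $\PP^N$}\label{appendix}

Assume that all the weights equal $1$. Condition \eqref{cond} then reads
$$I\Big(k+1-\sum_j\frac1{d_j}\Big)<n+1.$$

\subsection{} For $k=1$, it is equivalent to $I<d_1$, that is, to $n\leq2d_1-3$. This goes beyond the range $n\geq I^3$ of Abban and Zhuang \cite{AZ2}. It is, however, contained in the range $n\leq2d_1$ recently obtained by Liu and Xu \cite{LiuXu}, so Theorem \ref{main} gives no new ordinary hypersurface.

\subsection{} For $k\geq2$, Zhuang's theorem \cite{Zhuang20} requires $I=1$ and $n\geq10k$. Theorem \ref{main} applies to every multidegree of index one or two. In any index it applies as soon as $n+1\geq(k+1)I$, and for intersections of quadrics as soon as $n+1>(k/2+1)I$.

\begin{thebibliography}{99}

\bibitem{AZ1} H. Abban, Z. Zhuang, \emph{K-stability of Fano varieties via admissible flags}, Forum Math. Pi 10 (2022).

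\bibitem{AZ2} H. Abban, Z. Zhuang, \emph{Seshadri constants and K-stability of Fano manifolds}, Duke Math. J. 172 (2023).

\bibitem{Benoist} O. Benoist, \emph{Quelques espaces de modules d'intersections compl\`etes lisses qui sont quasi-projectifs}, J. Eur. Math. Soc. 16 (2014).

\bibitem{BJ} H. Blum, M. Jonsson, \emph{Thresholds, valuations, and K-stability}, Adv. Math. 365 (2020).

\bibitem{BLX} H. Blum, Y. Liu, C. Xu, \emph{Openness of K-semistability for Fano varieties}, Duke Math. J. 171 (2022).

\bibitem{BX} H. Blum, C. Xu, \emph{Uniqueness of K-polystable degenerations of Fano varieties}, Ann. of Math. 190 (2019).

\bibitem{CDG} L. Campo, K. DeVleming, T. Duarte Guerreiro, \emph{K-stability of complete intersections}, arXiv:2608.09293.

\bibitem{CFST} L. Campo, K. Fujita, T. Sano, L. Tasin, \emph{K-stability of Fano weighted hypersurfaces via plt flags and convex geometry}, arXiv:2601.02974.

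\bibitem{CS} T. Collins, G. Sz\'ekelyhidi, \emph{Sasaki--Einstein metrics and K-stability}, Geom. Topol. 23 (2019).

\bibitem{Dimca} A. Dimca, \emph{Singularities and coverings of weighted complete intersections}, J. reine angew. Math. 366 (1986).

\bibitem{ELM} L. Esser, L. Ji, J. Moraga, \emph{Symmetries of Fano varieties}, arXiv:2308.12958.

\bibitem{FujitaVal} K. Fujita, \emph{A valuative criterion for uniform K-stability of $\Q$-Fano varieties}, J. reine angew. Math. 751 (2019).

\bibitem{FujitaAlpha} K. Fujita, \emph{K-stability of Fano manifolds with not small alpha invariants}, J. Inst. Math. Jussieu 18 (2019).

\bibitem{FO} K. Fujita, Y. Odaka, \emph{On the K-stability of Fano varieties and anticanonical divisors}, Tohoku Math. J. 70 (2018).

\bibitem{Hu} Y. Hu, \emph{K-stability of a class of smooth Fano complete intersections}, arXiv:2610.03311.

\bibitem{KM} J. Koll\'ar, S. Mori, \emph{Birational geometry of algebraic varieties}, Cambridge Univ. Press, 1998.

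\bibitem{Li} C. Li, \emph{K-semistability is equivariant volume minimization}, Duke Math. J. 166 (2017).

\bibitem{LWX} C. Li, X. Wang, C. Xu, \emph{Algebraicity of the metric tangent cones and equivariant K-stability}, J. Amer. Math. Soc. 34 (2021).

\bibitem{LiuXu} K. Liu, H. Xu, \emph{K\"ahler--Einstein metrics on quartic hypersurfaces}, arXiv:2611.38927.

\bibitem{LXZ} Y. Liu, C. Xu, Z. Zhuang, \emph{Finite generation for valuations computing stability thresholds and applications to K-stability}, Ann. of Math. 196 (2022).

\bibitem{Morita} Y. Morita, \emph{K-stability of Fano 3-fold weighted complete intersections of index 1}, arXiv:2612.29089.

\bibitem{Okada} T. Okada, \emph{K-stability and birational rigidity of Fano 3-fold weighted complete intersections}, arXiv:2609.01389.

\bibitem{PS} V. Przyjalkowski, C. Shramov, \emph{Bounds for smooth Fano weighted complete intersections}, arXiv:1611.09556.

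\bibitem{Reid} M. Reid, \emph{The complete intersection of two or more quadrics}, Ph.D. thesis, Cambridge, 1972.

\bibitem{ST} T. Sano, L. Tasin, \emph{Delta invariants of weighted hypersurfaces}, preprint, 2024.

\bibitem{Temkin} M. Temkin, \emph{Metrization of differential pluriforms on Berkovich analytic spaces}, in Nonarchimedean and tropical geometry, Springer, 2016.

\bibitem{Wahl} J. Wahl, \emph{A cohomological characterization of $\PP^n$}, Invent. Math. 72 (1983).

\bibitem{XZ} C. Xu, Z. Zhuang, \emph{Open problems in K-stability of Fano varieties}, arXiv:2601.15576.

\bibitem{Zhuang20} Z. Zhuang, \emph{Birational superrigidity and K-stability of Fano complete intersections of index one}, Duke Math. J. 169 (2020).

\bibitem{Zhuang21} Z. Zhuang, \emph{Equivariant K-stability and optimal destabilization}, Invent. Math. 226 (2021).

\end{thebibliography}

\end{document}
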